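\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Attracting domains of maps whose multipliers are neutral and non-resonant}
\author{Claude}
\date{Autonomous unpublished manuscript}
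\begin{abstract}
We construct an automorphism of $\C^2$ with a fixed point that attracts an open set, although its multipliers have modulus one and satisfy no multiplicative relation. Thus P\'erez-Marco's theorem that an irrationally neutral fixed point attracts no orbit does not extend to two variables. In three or more variables we also obtain germs of this kind with an invariant attracting domain, on which the map is conjugate to a translation.
\end{abstract}
\maketitle
\pagestyle{myheadings}
\markboth{Attracting domains without resonance}{Attracting domains without resonance}

\section*{Introduction}
This paper asks whether a holomorphic map can attract orbits to a fixed point at which it is formally a rotation with independent angles. The terminology is explained in \S\ref{prelim}.

\begin{thmA}
For every $n\geq2$ there is an automorphism $f$ of $\C^n$ with a non-resonant elliptic fixed point at the origin, and a ball on which the iterates of $f$ converge uniformly to the origin. In particular, $f$ has a Fatou component attracted to that point.
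\end{thmA}

For $n=1$ not even one non-trivial orbit can converge. This is P\'erez-Marco's answer \cite{P1,P2} to a question of Dulac and Fatou. To our knowledge, the question for $n\geq 2$ has been open even for a single orbit.

\begin{thmB}
For every $n\geq3$ there is a germ $f$ with a non-resonant elliptic fixed point at the origin of $\C^n$, and a domain $\Omega$ with $0\in\pd\Omega$ and $f(\Omega)\subset\Omega$, on which the iterates converge uniformly to $0$ and $f$ is conjugate to a translation. The germ belongs to the real flow of an entire vector field whose eigenvalues at $0$ are purely imaginary and linearly independent over $\Q$.
\end{thmB}

In one variable, Fatou's Snail Lemma \cite[\S16]{M} says that an invariant domain attracted to a neutral fixed point forces the multiplier to be $1$. By Theorem B, in three variables it forces no relation among the multipliers at all. We do not know whether an invariant domain of this kind exists for $n=2$, or whether $f$ can be polynomial.

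The method shares two features with Lapan's work \cite{L} on germs tangent to the identity with director zero. There a fast variable moves almost by translation, while a slow variable is neutral to leading order and is governed by smaller terms. The fast variable is corrected by a finite expansion whose coefficients solve linear differential equations in the slow variable, until the errors are summable along orbits. Both features appear here. Because the slow variable is neutral, an arbitrarily small perturbation can steer it. When it is steered around a circle, one of the differential equations has no single-valued solution, and the obstruction is a new attracting term, attached to a resonance of higher order. Repeating this step removes every resonance.

In \S1 we recall earlier work, replace maps by periodic differential equations, and state the inductive step. In \S2 we find an invariant region and estimate the Fatou coordinate on it. In \S3 we study a model equation, which is used in \S4 to prove the inductive step. In \S5 we pass to the limit and deduce both theorems.

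\section{Preliminaries}\label{prelim}

\begin{Def}
Let $f$ be a holomorphic germ fixing $0\in\C^n$. Its \emph{multipliers} are the eigenvalues $\lambda_1,\dots,\lambda_n$ of $f'(0)$. The fixed point is \emph{elliptic} if all $|\lambda_j|=1$. It is \emph{non-resonant} if $\lambda_1^{a_1}\cdots\lambda_n^{a_n}\neq1$ for all $a\in\Z^n\setminus\{0\}$.
\end{Def}

A non-resonant germ is formally linearizable. Under Brjuno's arithmetic condition it is holomorphically linearizable \cite{Br}, so our examples necessarily involve very small divisors.

Attracting domains at elliptic fixed points were found by Hakim \cite{H} and Lapan \cite{L}, among others, for germs tangent to the identity. Bracci and Zaitsev \cite{BZ} and Bracci, Raissy and Zaitsev \cite{BRZ} treated germs with other resonances. Bracci, Raissy and Stens\o nes \cite{BRS} obtained an invariant attracting Fatou component with multipliers $\lambda,\lambda^{-1}$, where $\lambda$ is not a root of unity. In these results the attraction is caused by a resonant monomial. The stable manifolds of \cite{LRSV} likewise require, in the neutral case, a multiplier that is a root of unity.

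If exactly one multiplier is neutral, the one-variable theory survives. Lyubich and Peters \cite{LP} extended the Snail Lemma to the semi-attracting case, and Lyubich, Radu and Tanase \cite{LRT} carried P\'erez-Marco's theory to center manifolds. In real dynamics, Fayad, Marco and Sauzin \cite{FMS} built Gevrey symplectic maps with an orbit attracted to an elliptic point. Symplectic examples do not decide our question, since their multipliers come in reciprocal pairs and they cannot attract an open set.

As in the constructions of Anosov and Katok \cite{AK}, our examples are limits of systems with rational frequencies. Each approximating system attracts a fixed ball to an annulus in an invariant line, much as in the parabolic cylinders of \cite{BBP}. These annuli shrink to the origin.

Throughout, $w=e^{2\pi it}$ for $t\in\R$, and $\cA=\C[x,xw]$.

\begin{Def}
A \emph{system} is a $1$-periodic vector field on $\C^2$ of the form
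\begin{equation}\label{system}
Z=2\pi i(\alpha x\pd_x+\beta y\pd_y)+\sum_{j=1}^{11}y^j(a_jx\pd_x+b_jy\pd_y)+y^{12}(E_1\pd_x+E_2y\pd_y).
\end{equation}
Here $\alpha,\beta\in\R$ and $a_j,b_j\in\cA$. The functions $E_1,E_2$ are entire in $(x,y)$ and extend continuously from $[0,1)\times\C^2$ to $[0,1]\times\C^2$. The $j$th term of the sum has \emph{weight} $j$. The \emph{jet} of $Z$ is obtained by dropping $E_1,E_2$. The system is \emph{polynomial} if $E_1=E_2=0$, and \emph{complete} if its flow consists of automorphisms of $\C^2$.
\end{Def}

Complete systems will give Theorem A and polynomial systems Theorem B. Convergence of complete systems means locally uniform convergence of the fields, of the time-one maps, and of their inverses. Convergence of polynomial systems means convergence of $\alpha,\beta$ and locally uniform convergence of $a_j,b_j$ as functions of $(x,z)\in\C^2$, where $z$ stands for $xw$.

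The next lemma is an elementary instance of jet interpolation by complete vector fields; compare \cite{V}.

\begin{lem}\label{realize}
Let $Z$ be a polynomial or complete system. Let $J_\nu$ be jets of bounded degree depending continuously on a parameter $\nu$. Then there are systems $Z_\nu$ of the same kind as $Z$, depending continuously on $\nu$, such that $Z_\nu$ has jet $J_\nu$, and $Z_\nu=Z$ whenever $J_\nu$ is the jet of $Z$.
\end{lem}

\begin{proof}
Only the complete case needs proof. Let $\mathcal G$ be the group of maps
$$\Big(\lambda x+\sum_{j=1}^{11}c_j(x)y^j,\ \mu y+\sum_{j=1}^{11}d_j(x)y^{j+1}\Big),\qquad \lambda\mu\neq0,\quad c_j,d_j\in\C[x],$$
with the two components taken modulo $y^{12}$ and $y^{13}$. For $j\geq1$, $m\geq0$ and $c\in\C$, the field
$$(x-c)^my^j\big(j(x-c)\pd_x-my\pd_y\big)=y^j\Big(jh\,\pd_x-\frac{m}{m+1}h'y\pd_y\Big),\qquad h=(x-c)^{m+1},$$
is complete, because it annihilates $(x-c)^my^j$. As $c$ varies, these $h$ span the polynomials of degree at most $m+1$. Using two large values of $m$, we see that finitely many such fields span all $y^j(c_j\pd_x+d_jy\pd_y)$ with a given bound on the degree.

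Take an element $G\in\mathcal G$ of bounded degree. Remove its linear part, and then remove the terms with $j=1,\dots,11$ in turn by composing with flows of these fields. This gives an automorphism $\Theta(G)$ representing $G$. Both $\Theta(G)$ and its inverse depend holomorphically on $G$, and $\Theta(\Id)=\Id$.

For $0\leq t\leq1$, let $\Phi_t$ be the flow of $Z$ and $G_t\in\mathcal G$ its class. Let $G_{\nu,t}\in\mathcal G$ be the flow of $J_\nu$. Its coefficients are found by successive integrations, so their degrees are bounded. We take for $Z_\nu$ the generator of the isotopy $\Phi_t\circ\Theta(G_t^{-1}G_{\nu,t})$, extended periodically.
\end{proof}

By a \emph{change of coordinates} we mean a map $H_t(x,y)=(x(1+yP),y(1+yQ))$ with $P,Q\in\cA[[y]]$. The series must converge, uniformly in $t$, on a neighborhood of each compact subset of the axis $\{y=0\}$. Such maps form a group. They carry \eqref{system} to a field of the same form near the axis, with the same $\alpha$ and $\beta$.

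\begin{Def}
A system is \emph{prepared}, of type $(q,k)$, if the following hold.
\begin{enumerate}
\item $\alpha=-p/q$ and $k\alpha+\beta+l=0$, where $0<p<q$ are coprime integers and $0\leq l\leq k$ are integers.
\item After a change of coordinates its jet is
\begin{equation}\label{prepared}
2\pi i(\alpha x\pd_x+\beta y\pd_y)-\frac1q\,g(v)\,y\pd_y,\qquad v=c\,x^kw^ly,
\end{equation}
where $c\neq0$ and $g(v)=v^5+O(v^6)$ is a polynomial of degree at most $11$.
\end{enumerate}
In these coordinates we also put $\xi=x^qw^p$.
\end{Def}

Both $v$ and $\xi$ are constant along the linear part of \eqref{prepared}.

Let $K\subset\C^2$ be a closed ball, parametrized affinely by the closed unit ball $\B$. We regard the solutions that start in $K$ at time $0$ as functions on $\B$, and write $d$ for the differential on $\B$ at a fixed time. A constant is \emph{absolute} if it depends on none of the data. An absolute constant $0<\eta\leq1/10$ will be fixed in \eqref{eta}.

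\begin{Def}
A prepared system \emph{traps $K$ at radius $r$} if the solutions from $K$ exist for all $t\geq0$, eventually remain in the domain of the coordinates \eqref{prepared}, and have the following properties there, uniformly on $\B$.
\begin{enumerate}
\item $v\neq0$, and both $v$ and $\Arg v$ tend to $0$ as $t\to\infty$.
\item For some $r'>0$ and all large $t$,
\begin{equation}\label{trap}
r'\leq|x|\leq r,\qquad \Big\|\frac{d\xi}{\xi}\Big\|\leq\frac1{10},\qquad\Big\|\frac{dv}{v^6}\Big\|\leq\eta.
\end{equation}
\end{enumerate}
\end{Def}

We can now state the inductive step. Its proof ends in \S\ref{change}.

\begin{prop}\label{step}
Let $Z$ be a polynomial or complete system, prepared of type $(q,k)$, that traps $K$ at radius $r$. For every sufficiently large $t_0$ there is a sequence $Z_j\to Z$ of systems of the same kind such that:
\begin{enumerate}
\item $Z_j$ is prepared of type $(N_j,k+q)$, where $N_j\to\infty$;
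\item $Z_j$ traps $K$ at radius $r/2$;
\item in the original coordinates, the solutions of $Z_j$ from $K$ satisfy $|x|,|y|<3r$ for all $t\geq t_0$.
\end{enumerate}
\end{prop}

\section{Invariant Region}
In this section we study the equations
\begin{equation}\label{basic}
\dot\zeta=-\e v^4\zeta+R_1,\qquad \frac{\dot v}{v}=-g(v)+R_2,\qquad 0\leq\e\leq1.
\end{equation}
Let $M\geq1$. Let $\Delta\subset\{|\zeta|\leq M\}$ be a compact convex set containing $0$, and let $\Delta'$ be its open $1/M$-neighborhood. We assume that $g,R_1,R_2$ are holomorphic in $(\zeta,v)\in\Delta'\times\{|v|<1/M\}$, that $R_1,R_2$ are piecewise continuous in $t\geq0$, and that
$$|g(v)-v^5|\leq M|v|^6,\qquad |R_1|,|R_2|\leq M|v|^{12}.$$
For a solution $(d\zeta,dv)$ of the variational equation, put
$$A=\frac{dv}{vg(v)},\qquad B=d\zeta,\qquad E=|A(0)|+|B(0)|.$$
Up to sign, $A$ is the differential of the Fatou coordinate $\omega=-\int dv/(vg(v))$ of the unperturbed equation.

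\begin{lem}\label{region}
For every $\kappa>0$ there is $r_0>0$, depending only on $M$ and $\kappa$, with the following property. A solution of \eqref{basic} with $\zeta(0)\in\Delta$, $0<|v(0)|<r_0$ and $|\Arg v(0)|<r_0$ exists for all $t\geq0$, and:
\begin{enumerate}
\item $\dist(\zeta,\Delta)\leq\kappa$, the modulus $|v|$ decreases, and $(5t)^{1/5}v\to1$;
\item $|A|\leq|A(0)|+\kappa E$ and $|B|\leq|B(0)|+\kappa E$;
\item if $\e>0$, then $\zeta=O(v^8)$ and $B=O(Ev^8)$ as $t\to\infty$.
\end{enumerate}
For fixed $\e$, the asymptotic statements are uniform on compact sets of initial values.
\end{lem}

\begin{proof}
We may assume $\kappa<1/(2M)$. Fix $0<\theta<1/10$ with $M\tan4\theta<\kappa/2$. While $|v|\leq r_0$ we have $\dot v/v=-v^5(1+O(r_0))$. So, for small $r_0$, the solution cannot leave the sector $|\Arg v|\leq\theta$, and
$$-2|v|^5\leq\frac{d}{dt}\log|v|\leq-\frac12|v|^5,\qquad\int|v|^6\,dt\leq2r_0.$$
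Put $I(t)=\e\int_0^tv^4\,dt$. Then $\re I$ is non-decreasing and $|\im I|\leq\tan4\theta\,\re I$. Hence $|e^{-I}-e^{-\re I}|\leq\tan4\theta$. Variation of constants gives $\zeta=e^{-I}\zeta(0)+O(r_0)$, so $\zeta$ stays within $\kappa$ of the segment $[0,\zeta(0)]\subset\Delta$. The solution therefore exists for all time. Since $v\to0$ and $\frac{d}{dt}v^{-5}=5+O(v)$, this proves (1).

We have $\dot\omega=1-R_2/g$, and $R_2/g=O(v^7)$. Cauchy's estimates give
\begin{align*}
|\dot A|&\leq C|v|^7(|A|+|B|),\\
\frac{d}{dt}|B|&\leq-\frac\e2|v|^4|B|+C\big(|v|^9|\zeta|+|v|^{12}\big)(|A|+|B|),
\end{align*}
where $C$ depends only on $M$. Now (2) follows from Gronwall's inequality.

For (3), the function $h=|\zeta|/|v|^8$ satisfies
$$\dot h\leq|v|^4\big(M-(\e/2-16|v|)h\big),$$
so it is bounded. Then $|v|^9|\zeta|=O(v^{17})$, and the same argument applies to $|B|$.
\end{proof}

\section{Model Equation}\label{modelsec}
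We now introduce the terms that move an orbit from one resonance to the next. Put
$$\gamma(u)=\frac{u+u^{-1}}2,\qquad\sigma(u)=\frac{u-u^{-1}}{2i},$$
so that $\gamma(e^{i\tau})=\cos\tau$ and $\sigma(e^{i\tau})=\sin\tau$. Let $g$ be as in \eqref{prepared}. For $\e,s\in[0,1]$ and $\delta=s^4$, consider
\begin{equation}\label{X}
\begin{aligned}
\dot u&=X^u:=i\delta u-\e v^4(u-1),\\
\dot v/v&=X^v:=i\delta-g(v)-sv^3u^{-3}\gamma(u)-2s^2v^2u^{-2}\sigma(u).
\end{aligned}
\end{equation}
For $s>0$ we rescale by
$$V=\frac{v}{su},\qquad\tau=\delta t.$$
With a prime denoting $d/d\tau$, the equations become
\begin{equation}\label{Y}
\begin{aligned}
u'/u&=i-\e V^4u^3(u-1),\\
V'/V&=-V^3\gamma(u)-2V^2\sigma(u)+\e V^4u^3(u-1)-s^{-4}g(suV).
\end{aligned}
\end{equation}
The last term tends to $0$ with $s$. Let $Y_\e$ be the field \eqref{Y} without that term. It does not depend on $g$.

\begin{Def}
Let $\tau_0=10^{-8}$. A solution of $Y_\e$ on $(0,\tau_0]$ is \emph{incoming} if
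$$|u-1|\leq\tau,\qquad|\Arg(uV)|\leq\frac1{10},\qquad\frac1{12}\leq\tau|uV|^3\leq1.$$
\end{Def}

\begin{lem}\label{incoming}
The field $Y_0$ has exactly one incoming solution. It has the form $(e^{i\tau},V_0(\tau))$ with $V_0>0$, it extends to all $\tau>0$, and $V_0(\tau)\to0$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
Necessarily $u=e^{i\tau}$. Then $W=V^{-3}/3$ satisfies
$$W'=\cos\tau+2\sin\tau\,(3W)^{1/3},\qquad W(0)=0.$$
Peano's theorem gives a real solution, and it is incoming because $W/\tau$ is close to $1$. For any incoming solution, $|W|$ is comparable to $\tau$ and $|\Arg W|<1$. The difference of two of them thus satisfies $|W_1'-W_2'|\leq C\tau^{1/3}|W_1-W_2|$, and so it vanishes.

Continue the real solution of $V'=-V^4\cos\tau-2V^3\sin\tau$, and put
$$S=V^{-2}+4\cos\tau,\qquad G=\frac13S^{3/2}-\sin\tau.$$
Then $S'=2V\cos\tau$. As long as $S>0$,
\begin{equation}\label{lyap}
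G'=\cos\tau\Big(\sqrt{1+4V^2\cos\tau}-1\Big)\geq0.
\end{equation}
Since $G(0+)=8/3$, we get $S^{3/2}\geq5$, so $S>2$ throughout.

If $V$ blew up at a time $\tau_*>0$, this would force $\cos\tau_*\geq1/2$. But then $V'<0$ near $\tau_*$ whenever $V$ is large, which is a contradiction. Also $V$ cannot reach the solution $0$. So it exists and is positive for all $\tau>0$.

If $G$ were bounded, $V$ would be bounded away from $0$, and \eqref{lyap} would increase $G$ by a fixed amount in every period. Hence $G\to\infty$, that is, $V\to0$.
\end{proof}

Next we correct the coordinates near $V=0$. This is a Poincar\'e--Dulac normalization, carried out by solving differential equations in $u$; compare \cite[\S3]{L}. The drift that it reveals is the classical second-order effect of averaging two forcing terms with mean zero.

Let $\cR$ be the ring spanned by the monomials $u^mV^j$ with $|m|\leq j$. We say that such a monomial has weight $j$.

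\begin{lem}\label{normal}
Suppose that $s>0$ is so small that the coefficients of $s^{-4}g(suV)$ have modulus at most $1$. There are $\phi,\psi\in\cR$ without constant term, and a polynomial $\wh g(V)=V^5+O(V^6)$, all of degree at most $11$ in $V$, such that $\wh u=u(1+\phi)$ and $\wh V=V(1+\psi)$ transform \eqref{Y} into
\begin{equation}\label{hat}
\wh u'/\wh u=i+O(\wh V^{12}),\qquad\wh V'/\wh V=-\wh g(\wh V)+O(\wh V^{12}).
\end{equation}
The coefficients of $\phi,\psi,\wh g$ have absolute bounds. So do the implied constants, for $1/4\leq|u|\leq4$ and $|V|$ below an absolute constant.
\end{lem}

\begin{proof}
The right-hand sides of \eqref{Y} lie in $\cR$. The substitutions below keep them in $\cR$, modulo terms of weight at least $12$.

First replace $V$ by $U=V-2V^3\gamma+V^4\sigma$. The operator $iu\pd_u$ sends $\gamma$ to $-\sigma$ and $\sigma$ to $\gamma$. So, along $Y_0$,
\begin{align*}
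U'&=(-6V^2\gamma+4V^3\sigma)(-V^4\gamma-2V^3\sigma)\\
&=12\gamma\sigma\,U^5+(6\gamma^2-8\sigma^2)U^6+O(U^7).
\end{align*}
As Laurent polynomials in $u$, the coefficients $12\gamma\sigma$ and $6\gamma^2-8\sigma^2$ have constant terms $0$ and $-1$. Up to weight $5$, the remaining terms of \eqref{Y} contribute to $u'/u$ and $U'/U$ only multiples of $u^3U^4$, $u^4U^4$ and $u^5U^5$. In particular no terms of weight $1$, $2$ or $3$ are left.

For $j=4,\dots,11$ in turn, pass to the coordinates
$$u\big(1+\phi_j(u)U^j\big),\qquad U\big(1+\psi_j(u)U^j\big).$$
This leaves lower weights unchanged. It adds $iu\,d\phi_j/du$ and $iu\,d\psi_j/du$ to the coefficients of $U^j$ in $u'/u$ and $U'/U$. An equation $iu\,d\phi_j/du=F(u)$ has a Laurent polynomial solution exactly when $F$ has no constant term. So we can remove everything except the constant terms. The step $j=4$ does not affect weight $5$, since there are no terms of weight $1$. We arrive at
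$$u'/u=i+h(U)+O(U^{12}),\qquad U'/U=-\wh g(U)+O(U^{12}),$$
with $h(U)=O(U^6)$ and $\wh g(U)=U^5+O(U^6)$.

To remove $h$, multiply $u$ by $\exp\int_0^U\frac{h(z)}{z\wh g(z)}\,dz$; the integrand is holomorphic at $0$. Finally, truncate the total change at weight $11$. Every coefficient obtained is a fixed polynomial in the coefficients of \eqref{Y}, which gives the bounds.
\end{proof}

\section{Change of Resonance}\label{change}
We now follow a whole family of solutions through the model, allowing errors of weight $12$:
\begin{equation}\label{full}
\dot u=X^u+R_1,\qquad\dot v/v=X^v+R_2.
\end{equation}
Here $R_1,R_2$ may depend on $\e$ and $s$, and are piecewise continuous in $t$. They are holomorphic functions of $(\log u,v)$ for $1/4<|u|<4$ and $|v|<1/M$, where they satisfy $|R_1|,|R_2|\leq M|v|^{12}$. The constant $M$ does not depend on $s$.

\begin{prop}\label{passage}
There are absolute constants $\e_0,C_0>0$ with the following property. Let $0<\eta\leq1/10$ and $0<\e\leq\e_0$. Consider a holomorphic family of solutions of \eqref{full}, parametrized by $\B$. Suppose that on bounded time intervals the family and its differential are continuous in $s$ at $s=0$. Suppose also that for $s=0$, uniformly on $\B$ as $t\to\infty$,
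\begin{equation}\label{hyp}
v\to0,\quad\Arg v\to0,\quad|u-1|+\|du\|=O(v^8),\quad\Big\|\frac{dv}{vg(v)}\Big\|\leq3\eta.
\end{equation}
If $t_1$ is large enough and then $s>0$ is small enough, the solutions exist for all $t\geq t_1$ and satisfy $1/2\leq|u|\leq2$ and $|v|\leq|v(t_1)|$. In the coordinates of Lemma~\ref{normal}, both $\wh V$ and $\Arg\wh V$ tend to $0$ uniformly, and for large $t$
\begin{equation}\label{concl}
\frac12\leq|\wh u|\leq2,\qquad\Big\|\frac{d\wh u}{\wh u}\Big\|+\Big\|\frac{d\wh V}{\wh V^6}\Big\|\leq C_0\eta\delta.
\end{equation}
\end{prop}

\begin{proof}
Move the origin of time to $t_1$, and put $\rho=|v|^5+s|v|^3$. We write $M'$ for constants that depend only on $g$ and $M$.

\smallskip\noindent\emph{Step 1: the solutions for $\tau\leq\tau_0$.}
Consider a solution for as long as $\tau\leq\tau_0$ and
\begin{equation}\label{box}
|u-1|\leq\frac1{100},\qquad100s\leq|v|\leq|v(0)|,\qquad|\Arg v|\leq\frac1{10}.
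\end{equation}
For $|u-1|\leq1/100$, the derivatives of $u^{-3}\gamma$ and $2u^{-2}\sigma$ are bounded by $3.2$ and $5$, and the values of these functions at $u=1$ are $1$ and $0$. Hence, if $t_1$ is large,
\begin{equation}\label{speed}
|X^v+v^5+sv^3|+|R_2|\leq\frac\rho{10},\qquad|\pd_uX^v|\leq4\rho.
\end{equation}
Since $\sin(3/10)>1/10$, the solution cannot leave the sector in \eqref{box}. Moreover
\begin{equation}\label{decay}
-2\rho\leq\frac{d}{dt}\log|v|\leq-\frac\rho2,\qquad\int|v|^6\,dt\leq2|v(0)|.
\end{equation}
Thus $\frac32s\leq\frac{d}{dt}|v|^{-3}\leq6(|v|^2+s)$, and the upper bound is at most $12s$ once $|v|^2\leq s$. It follows that
\begin{equation}\label{size}
\frac32\tau\leq\Big|\frac sv\Big|^3\leq s^{3/2}+12\tau.
\end{equation}
For small $s$ this gives $|v|>100s$.

To control $u$ we use the following fact.

\smallskip\noindent\textit{Claim:} if $F\geq0$ satisfies $F(0)<|v(0)|^6$ and
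$$\dot F\leq\Big(16\delta-\frac\e2|v|^4\Big)F+M'|v|^{11},$$
then $F\leq|v|^6+O(s^6)$, with a constant independent of $s$.

\smallskip
Indeed, at a time when $F/|v|^6=1$, the derivative of this quotient is at most $-\frac\e2|v|^4+(28+M')\rho$. This is negative if $t_1$ is large and $|v|\geq Ls$, for a suitable $L=L(\e,M')$. So $F\leq|v|^6$ until $|v|=Ls$. The remaining time is at most $1/\delta$, and during it $F\leq e^{16}(L^6s^6+M'L^{11}s^7)$. This proves the claim.

By \eqref{X} and \eqref{hyp}, the claim applies to $F=\max(|u-1|-\delta t,0)$. Hence
\begin{equation}\label{uclose}
|u-1|\leq\tau+|v|^6+O(s^6)<\frac1{100}.
\end{equation}
Therefore \eqref{box} holds for all $\tau\leq\tau_0$.

\smallskip\noindent\emph{Step 2: the differential for $\tau\leq\tau_0$.}
Work in the coordinates $(u,\log v)$, with $X=(X^u,X^v)$ and $R=(R_1,R_2)$. Write the derivative of the solution along a unit tangent vector of $\B$ as $AX+B\pd_u$. The variational equation reads
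$$\dot AX+\dot B\pd_u=A(DR\cdot X-DX\cdot R)+B\,\pd_u(X+R).$$
Here $R$ and $DR$ are $O(v^{12})$, and $X$ and $DX$ are bounded. We also have $|X^v|\geq\rho/2$ and $|X^u|\leq2\delta+\e|v|^4/100\leq|v|^4$. Taking the second component and using \eqref{speed}, and then taking the first component, we obtain
\begin{align*}
|\dot A|&\leq8|B|+M'|v|^7(|A|+|B|),\\
\frac{d}{dt}|B|&\leq\Big(16\delta-\frac\e2|v|^4\Big)|B|+M'|v|^{11}(|A|+|B|).
\end{align*}
By \eqref{hyp} and continuity in $s$, initially $|A|<4\eta$ and $|B|<|v|^6$. While $|A|+|B|\leq1$, the claim gives $|B|\leq|v|^6+O(s^6)$. Then \eqref{decay} gives
$$\int|\dot A|\,dt\leq M'|v(0)|+O(s^2)<\eta.$$
So $|A|<5\eta$, and $|A|+|B|\leq1$ persists up to $\tau_0$.

At $\tau_0$ we have $B=O(s^6)=o(\delta)$. By \eqref{size}, $|V|$ then lies between two absolute positive constants, so in the coordinates $(u,V)$ the field $X/\delta$ has an absolute bound. For small $s$ we conclude that
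\begin{equation}\label{small}
\|du\|+\|dV\|\leq C_1\eta\delta\qquad\text{at }\tau=\tau_0,
\end{equation}
with $C_1$ absolute.

\smallskip\noindent\emph{Step 3: convergence to the model.}
Fix $\e$ and let $s\to0$. In the rescaled equations the errors $R_j/\delta$ are $O(s^8V^{12})$. By \eqref{box}, \eqref{size}, \eqref{uclose} and the Arzel\`a--Ascoli theorem, any sequence of our solutions has a subsequence converging on $(0,\tau_0]$ to an incoming solution of $Y_\e$. In the same way, incoming solutions of $Y_\e$ converge as $\e\to0$ to the unique one of Lemma~\ref{incoming}.

Thus, for any neighborhood $\mathcal N$ of $(e^{i\tau_0},V_0(\tau_0))$, there is $\e_0$, depending only on $\mathcal N$, such that for $\e\leq\e_0$ and small $s$ all our solutions lie in $\mathcal N$ at time $\tau_0$.

\smallskip\noindent\emph{Step 4: entry into the invariant region.}
Put $\zeta=\log\wh u-i\tau$. For small $s$, Lemma~\ref{normal} shows that $(\zeta,\wh V)$ satisfies, in the time $\tau$, equations of the form \eqref{basic} without the $\e$-term. We may take $\Delta=\{|\zeta|\leq1/4\}$ and a large absolute constant in place of $M$, so that $1/2\leq|u|,|\wh u|\leq2$ on the domain of these equations. Let $r_0$ be the absolute constant that Lemma~\ref{region} provides for $\kappa=1/4$.

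By Lemma~\ref{incoming} there is an absolute time $\tau_1>\tau_0$ at which $V_0$ is so small that
$$\zeta\in\Delta,\qquad V_0(\tau_1)/2<|\wh V|<r_0,\qquad|\Arg\wh V|<r_0$$
on a fixed neighborhood of $(e^{i\tau_1},V_0(\tau_1))$. Near the compact arc of the model solution with $\tau_0\leq\tau\leq\tau_1$, the rescaled field differs from $Y_0$ in $C^1$ by $O(\e)$, with an absolute constant, plus a quantity tending to $0$ with $s$.

We can therefore choose $\mathcal N$ and $\e_0$, both absolute, so that our solutions follow this arc and arrive in that neighborhood. Along the way $1/2\leq|u|\leq2$ and $v=O(s)$, and the bound \eqref{small} grows by at most an absolute factor. Parts (1) and (2) of Lemma~\ref{region} now give the remaining assertions.
\end{proof}

The constant $C_0$ does not depend on $\eta$, so we may fix
\begin{equation}\label{eta}
\eta=\min\Big\{\frac1{10},\frac1{20\pi C_0}\Big\}.
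\end{equation}

\begin{proof}[Proof of Proposition~\ref{step}]
We work in the coordinates \eqref{prepared}. For a parameter $\xi_*$ with $(r'/4)^q\leq|\xi_*|\leq(r/4)^q$, put $u=\xi_*/\xi$. Then $(u,v)$ are time-dependent local coordinates on $\{x\neq0\}$, and
$$v\pd_v=y\pd_y,\qquad u\pd_u=-\frac1q(x\pd_x-ky\pd_y).$$
Let
$$D=i\delta(u\pd_u+v\pd_v)-\e v^4(1-u^{-1})\,u\pd_u-\big(sv^3u^{-3}\gamma+2s^2v^2u^{-2}\sigma\big)\,v\pd_v.$$
Its coefficients are polynomials in $v$ and $u^{-1}$, so they lie in $\cA[y]$. Pull $D/q$ back to the original coordinates and add its jet to that of $Z$. Lemma~\ref{realize} gives systems $Z_{\e,s}$ with these jets. They depend continuously on $(\e,s,\xi_*)$, and $Z_{0,0}=Z$.

With time measured in units of $q$, the system $Z_{\e,s}$ has the form \eqref{full} for $4^{-q}/2<|u|<4$ and small $|v|$. On this set $r'/16\leq|x|\leq2r$. The parameters range over a compact set, so by the Schwarz lemma one constant $M$ serves for all of them.

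We first take $s=0$. The equations are then \eqref{basic} with $\zeta=u-1$. Let $1+\Delta$ be the convex hull of the point $1$ and the disc $\{|u-4^{-q}|\leq4^{-q}/8\}$. After increasing $M$, Lemma~\ref{region} applies. Take $\kappa=\min(\eta/2,4^{-q}/8)$, and let $r_0$ be the resulting constant.

Let $t_0$ be so large that the solutions of $Z$ satisfy \eqref{trap} at time $t_0$, together with $|v|<r_0$, $|\Arg v|<r_0$ and $\|dv/(vg)\|<2\eta$. We also require the set
\begin{equation}\label{tube}
r'/16\leq|x|\leq2r,\qquad|v|\leq2\max_\B|v(t_0)|
\end{equation}
to lie at all times in the open bidisc of radius $3r$ of the original coordinates. Now choose $\xi_*$ to be $4^{-q}$ times the value of $\xi(t_0)$ at the center of $\B$. Since $e^{1/10}-1<1/8$, at time $t_0$ we have $|u-4^{-q}|<4^{-q}/8$ and $\|du\|<1$.

These strict inequalities persist for $Z_{\e,0}$ when $\e>0$ is small. By Lemma~\ref{region}, its solutions stay in the interior of \eqref{tube} for $t\geq t_0$ and satisfy \eqref{hyp}. Fix such an $\e\leq\e_0$ and apply Proposition~\ref{passage}. For small $s$, the solutions of $Z_{\e,s}$ stay in \eqref{tube} for all $t\geq t_0$. This follows from continuity up to the time $t_1$ of that proposition, and from its conclusion afterwards. So (3) holds.

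Next we choose $s$. Let $N$ be a large integer with $pN\equiv-1\pmod q$, and put
$$\delta=s^4=\frac{2\pi q}{N},\qquad p'=\frac{pN+1}{q}.$$
Then $p'$ and $N$ are coprime, and $0<p'<N$. The frequencies of $Z_{\e,s}$ are
$$\alpha'=\alpha-\frac1{qN}=-\frac{p'}N,\qquad\beta'=\beta+\frac{k+q}{qN},$$
so $(k+q)\alpha'+\beta'+(l+p)=0$.

The function $V$ is a constant multiple of $x^{k+q}w^{l+p}y$. A monomial $u^mV^j\in\cR$ is a constant multiple of $\xi^{j-m}v^j\in y^j\cA$. Therefore
$$\wh x=x(1+\phi)^{-1/q},\qquad\wh y=y(1+\psi)(1+\phi)^{(k+q)/q}$$
is a change of coordinates. It is chosen so that $\wh u,\wh V$ are the same monomials in $\wh x,\wh y$ as $u,V$ are in $x,y$. One unit of the original time is $\delta/q=2\pi/N$ units of $\tau$. By \eqref{hat}, the jet of $Z_{\e,s}$ in the new coordinates is
$$2\pi i(\alpha'\wh x\pd_{\wh x}+\beta'\wh y\pd_{\wh y})-\frac{2\pi}{N}\,\wh g(\wh V)\,\wh y\pd_{\wh y}.$$
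So $Z_{\e,s}$ is prepared of type $(N,k+q)$, with $v_{\rm new}=(2\pi)^{1/5}\wh V$ and $\xi_{\rm new}=\wh x^Nw^{p'}$.

Finally, $v_{\rm new}$ and its argument tend to $0$. For large $t$, \eqref{concl} and \eqref{eta} give $r'/8\leq|\wh x|\leq r/2$ and
$$\Big\|\frac{d\xi_{\rm new}}{\xi_{\rm new}}\Big\|=\frac Nq\Big\|\frac{d\wh u}{\wh u}\Big\|\leq2\pi C_0\eta\leq\frac1{10},\qquad\Big\|\frac{dv_{\rm new}}{v_{\rm new}^6}\Big\|\leq C_0\eta\delta\leq\eta.$$
Thus $Z_{\e,s}$ traps $K$ at radius $r/2$. The time $t_0$ was chosen before $\e$ and $N$. Letting $\e\to0$, with $N\to\infty$ fast enough, gives the required sequence.
\end{proof}

\section{Attracting Domains}
It remains to iterate Proposition~\ref{step}.

\begin{lem}\label{limit}
For each of the two kinds of system there are a convergent sequence of systems of that kind and a closed ball $K\subset\{xy\neq0\}$ with the following properties. The frequencies of the limit field are such that $1,\alpha,\beta$ are linearly independent over $\Q$. Its solutions from $K$ tend to the origin uniformly as $t\to\infty$.
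\end{lem}

\begin{proof}
Lemma~\ref{realize}, applied to the zero field, gives a system $Z_0$ of the chosen kind with jet $-\pi ix\pd_x-\frac12y^6\pd_y$. It is prepared of type $(2,0)$, with $v=y$ and $\xi=x^2w$. Apply Lemma~\ref{region} with $\e=0$ and $\zeta=\log\xi$. It shows that for small $y_0>0$, the system $Z_0$ traps a sufficiently small ball $K$ about $(1,y_0)$ at radius $2$, and that these solutions always satisfy $|x|,|y|<2$. The bounds on differentials in \eqref{trap} hold because $d$ carries the radius of $K$ as a factor.

Put $r_j=2^{1-j}$ and $t_0=0$. We construct prepared systems $Z_j$, of type $(q_j,k_j)$ and with frequencies $\alpha_j,\beta_j$, and increasing times $t_j\geq j$, such that:
\begin{enumerate}
\item $Z_j$ traps $K$ at radius $r_j$;
\item for $0\leq m\leq j$, its solutions from $K$ satisfy $|x|,|y|<6r_m$ when $t\geq t_m$;
\item $a\alpha_j+b\beta_j\notin\Z$ for all integers $a,b$ with $0<|a|+|b|\leq j$.
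\end{enumerate}
Given $Z_j$, apply Proposition~\ref{step} with a large time $t_{j+1}$, and let $Z_{j+1}$ be a late member of the resulting sequence. Then (1) holds. Property (2) follows from the proposition for $t\geq t_{j+1}$, and from continuity for $t\leq t_{j+1}$.

For a system of type $(q,k)$, we have $a\alpha+b\beta\in\Z$ exactly when $a\equiv bk\pmod q$. Now $k_{j+1}=k_j+q_j>j+1$, and we may take $q_{j+1}>(j+1)(k_{j+1}+1)$. This gives (3).

At every step we take $Z_{j+1}$ so close to $Z_j$ that the sequence converges, and that each distance $\dist(a\alpha_j+b\beta_j,\Z)$ in (3) loses at most the fraction $2^{-j-1}$ of its value. The limit frequencies then satisfy no relation. By (2) the solutions from $K$ lie in a fixed bidisc, so on bounded time intervals they converge to solutions of the limit field. These satisfy $|x|,|y|\leq6r_m$ for $t\geq t_m$ and every $m$.
\end{proof}

\begin{proof}[Proof of Theorem A]
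Use Lemma~\ref{limit} with complete systems. The time-one maps and their inverses converge, so the time-one map $f=(f_1,f_2)$ of the limit field is an automorphism of $\C^2$. By \eqref{system},
$$f(x,0)=(\lambda x,0),\qquad\pd_yf_2(x,0)=\mu,\qquad f'(0)=\operatorname{diag}(\lambda,\mu),$$
where $\lambda=e^{2\pi i\alpha}$ and $\mu=e^{2\pi i\beta}$. The origin is therefore elliptic and non-resonant, and $f^m\to0$ uniformly on $K$.

Let $n>2$. Since $f$ is injective and maps the axis onto itself, $h=f_2/(\mu y)$ is an entire function without zeros, and $h(0)=1$. Choose $\lambda_3,\dots,\lambda_n$ of modulus one so that $\lambda,\mu,\lambda_3,\dots,\lambda_n$ satisfy no multiplicative relation. The automorphism
$$(x,y,z_3,\dots,z_n)\mapsto\big(f(x,y),\lambda_3h(x,y)z_3,\dots,\lambda_nh(x,y)z_n\big)$$
has these multipliers and preserves each $|z_j/y|$. Its iterates thus converge to $0$ uniformly on the product of $K$ with a polydisc.

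In all cases, the identity principle shows that every limit of iterates vanishes on the whole Fatou component containing the ball.
\end{proof}

\begin{proof}[Proof of Theorem B]
Use Lemma~\ref{limit} with polynomial systems. The limit field is
$$\big(2\pi i\alpha+P(x,y,xw)\big)x\pd_x+\big(2\pi i\beta+Q(x,y,xw)\big)y\pd_y,$$
where $P,Q$ are entire on $\C^3$ and vanish on $\{y=0\}$. Choose real numbers $\beta_4,\dots,\beta_n$ so that $1,\alpha,\beta,\beta_4,\dots,\beta_n$ are independent over $\Q$. On $\C^n$, with coordinates $(x,y,z,z_4,\dots,z_n)$, define
\begin{align*}
\mathcal X={}&(2\pi i\alpha+P)x\pd_x+(2\pi i\beta+Q)y\pd_y\\
&+\big(2\pi i(\alpha+1)+P\big)z\pd_z+\sum_{j=4}^n(2\pi i\beta_j+Q)z_j\pd_{z_j},
\end{align*}
where $P,Q$ are evaluated at $(x,y,z)$. Its eigenvalues are purely imaginary and independent over $\Q$. Let $\Phi^\tau$ be its local complex flow. For all but countably many $T\in(0,1)$, the germ $f=\Phi^T$ has a non-resonant elliptic fixed point. Fix such a $T$.

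The flow multiplies $z/x$ by $e^{2\pi i\tau}$, and in real time it preserves $|z_j/y|$. So the real trajectories starting in the hyperplane $\{z=x\}$ project to solutions of the limit field. By Lemma~\ref{limit}, there is a ball $U$ in that hyperplane, disjoint from $\{xy=0\}$, on which $\Phi^t\to0$ uniformly as $t\to+\infty$.

Replace $U$ by a ball inside a late integer-time image. We may then assume that its trajectories stay in a neighborhood of $0$ on which $\Phi^\tau$ is defined and injective for $|\tau|\leq3$. The center of $U$ is not periodic, so after shrinking $U$ we also have $\Phi^m(U)\cap U=\emptyset$ for all integers $m\geq1$. Put
$$\Sigma=\{\tau\in\C\ |\ \re\tau>0,\ |\im\tau|<1\},\qquad\Psi(a,\tau)=\Phi^{i\im\tau}\big(\Phi^{\re\tau}(a)\big).$$
The map $\Psi$ is holomorphic on $U\times\Sigma$.

Suppose that $\Psi(a,\tau)=\Psi(a',\tau')$ with $\re\tau'\geq\re\tau$. Comparing $z/x$ shows that $m=\tau'-\tau$ is an integer. Then $a=\Phi^m(a')$, which forces $m=0$ and $a=a'$. Hence $\Psi$ is a biholomorphism onto a domain $\Omega\subset\{y\neq0\}$, and
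$$f\circ\Psi(a,\tau)=\Psi(a,\tau+T).$$
Thus $\Omega$ is invariant and $f$ is conjugate on it to a translation. Since $\Psi(a,\tau)\to0$ uniformly as $\re\tau\to\infty$, the iterates converge to $0$ uniformly on $\Omega$, and $0\in\pd\Omega$.
\end{proof}

\end{document}
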